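\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ve}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}
\numberwithin{equation}{section}

\title{Absence of measurable rigidity in area-preserving flows on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the measurable dynamics of a typical minimal area-preserving flow does not determine its phase portrait. On a closed surface of genus at least three, almost every locally Hamiltonian flow with only simple saddles and no saddle connections is measure-theoretically isomorphic to continuum many smooth flows, no two of which are topologically equivalent. This remains true inside any set of periods of positive measure, so rigidity cannot be restored by a Diophantine condition. The same holds for typical translation flows in these genera. The proof slides a handle along a nearly closed orbit at infinitely many scales, and uses the cancellations responsible for absence of mixing to control the resulting time change.
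\end{abstract}

\section{Definitions and main results}

\subsection{The isomorphism problem for multi-valued Hamiltonian flows}

Let $S$ be a closed oriented surface of genus $g\geq2$. A smooth closed $1$-form $\omega$ and a smooth area form $\Omega$ define a vector field $X$ by $\iota_X\Omega=\omega$. Its flow, which we call the flow $(\omega,\Omega)$, preserves $\Omega$ and is locally Hamiltonian. We consider flows whose fixed points are simple saddles, forming a set $\Sigma$ of $2g-2$ points, and which have no saddle connections. Such flows are minimal. A property is \emph{typical} if it holds whenever the period class $[\omega]\in H^1(S,\Sigma;\R)$ lies outside a Lebesgue null set.

Two flows are \emph{isomorphic} if they are conjugate by a measure-preserving bijection between sets of full measure. They are \emph{topologically equivalent} if a homeomorphism of $S$ carries the orbits of one onto the orbits of the other.

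Ulcigrai proved that typical flows in this class are weakly mixing \cite{U1} and not mixing \cite{U2}. The natural next problem is to classify them up to isomorphism. The model for flows with shearing is Ratner's rigidity theorem: isomorphisms between horocycle flows, and between their smooth time changes, come from the underlying geometry \cite{R1,R2}. The weakest analogue for surface flows would say that, after a null set of periods is discarded, isomorphic flows are topologically equivalent. Our main result is that this fails in every genus $g\geq3$, whichever null set is discarded.

\begin{thm}\label{main}
Let $g\geq3$ and let $\cA\subset H^1(S,\Sigma;\R)$ be measurable. There is a null set $\mathcal N$ with the following property. Let $(\omega,\Omega)$ be a flow whose fixed points are simple saddles at $\Sigma$, with no saddle connections and with $[\omega]\in\cA\setminus\mathcal N$. Then every $C^\infty$ neighbourhood of $(\omega,\Omega)$ contains continuum many flows $(\omega_\theta,\Omega_\theta)$ such that
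\begin{itemize}
\item[(a)] each of them is isomorphic to $(\omega,\Omega)$;
\item[(b)] no two of them are topologically equivalent;
\item[(c)] each of them has no saddle connections and coincides with $(\omega,\Omega)$ near $\Sigma$, the form $\omega_\theta-\omega$ is exact, and $[\omega_\theta]\in\cA$.
\end{itemize}
\end{thm}

Thus no collection of isomorphism invariants can recover the foliation of a typical flow, even up to countably many possibilities. Nothing is assumed about $\Omega$ or about the eigenvalues at the saddles. The construction needs three handles, and we do not know what happens in genus two. We also do not claim to describe the whole isomorphism class.

\subsection{Special flows with moving singularities}

\paragraph{Interval exchanges.}
Let $T=(\lambda,\pi)$, $\lambda\in\R^d_+$, be an interval exchange transformation (IET) of $I=[0,|\lambda|)$, where $|\lambda|=\sum\lambda_\alpha$, with intervals $I_\alpha$. Its vector of translations is $W_\pi\lambda$, where $W_\pi$ is an antisymmetric integer matrix. Put $H(\pi)=W_\pi\R^d$. We identify vectors with functions that are constant on each $I_\alpha$. An irreducible $\pi$ is \emph{principal of genus $g$} if its suspensions have $2g-2$ simple singularities and no marked points. Then $d=4g-3$. We again write $\Sigma$ for the set of singularities.

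Each $I_\alpha$ has two \emph{ends}. We set $\sgn v=1$ for a left end and $\sgn v=-1$ for a right end. Each of the $2d$ ends $v$ is attached to a singularity $p(v)$, its \emph{type}, and the partition of the ends by type depends only on $\pi$ (see \cite{V,Y}). The \emph{boundary} of a function $f$ at $p\in\Sigma$ is
\[
\partial_pf=\lim_{t\to0^+}\sum_{p(v)=p}\sgn v\cdot f(v+t\sgn v).
\]

Let $z\in\R^\Sigma$ be small, and zero at the type of the left endpoint of $I$. Moving every end $v$ by $z_{p(v)}$ gives new lengths $\lambda(z)$ and an IET $T_z$ of an interval $I_z$. The vectors $\lambda(z)-\lambda$ span $\ker W_\pi$. Hence all the $T_z$ have the same translations, and $H(\pi)$ is the space of vectors with zero boundary.

\paragraph{Roof functions.}
\begin{defn}\label{adm}
A family of functions $f_z\geq c>0$ on $I_z$, defined for small $z$, is \emph{admissible} if the following hold.
\begin{itemize}
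\item[(i)] If $x$ is in the interval $\alpha$ of $T_z$, at distances $t,t'$ from its ends $v,v'$, then
\[
f_z(x)=\tau_v(t)+\tau_{v'}(t')+e_\alpha(x,z).
\]
Here $e_\alpha$ is smooth up to the boundary. The smooth functions $\tau_v$ do not depend on $z$ and satisfy, for some constants $C_v$ and $C$,
\[
|\tau_v'(t)+C_v/t|\leq Ct^{-1/2},\qquad |\tau_v''(t)|\leq Ct^{-2},\qquad|\tau_v'''(t)|\leq Ct^{-3}.
\]
\item[(ii)] $\partial_pf_z=0$ for all $p$ and $z$.
\item[(iii)] $\int_{I_z}f_z$ does not depend on $z$.
\end{itemize}
\end{defn}

Condition (ii) forces the logarithmic singularities to be symmetric at each saddle:
\begin{equation}\label{sym}
\sum_{p(v)=p}\sgn v\cdot C_v=0\qquad(p\in\Sigma).
\end{equation}
We show in \S\ref{reduction} that return times of surface flows form admissible families, and deduce Theorem \ref{main} from the next result.

\begin{thm}\label{special}
Let $\pi$ be principal of genus $g\geq3$ and let $\cA\subset\R^d_+$ be measurable. Almost every $\lambda\in\cA$ has the following property. For every admissible family and every $\ve>0$ there are continuum many $z$, with $|z|<\ve$ and $\lambda(z)\in\cA$, and for each of them a vector $\psi\in H(\pi)$ with $|\psi|<\ve$, such that the special flow over $T_z$ under $f_z+\psi$ is isomorphic to the special flow over $T$ under $f_0$.

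If $f_z=h$ is a fixed positive vector of $H(\pi)$, one can take $\psi=0$. If moreover $h=(1,\dots,1)$, then $T_z$ is isomorphic to $T$.
\end{thm}

\begin{cor}\label{translation}
Let $g\geq3$. The vertical flow of almost every translation surface of genus $g$ is isomorphic to continuum many translation flows of genus $g$, no two of which are topologically equivalent. If $\pi$ is principal of genus $g$ and $(1,\dots,1)\in H(\pi)$, then almost every IET with permutation $\pi$ is isomorphic to continuum many IETs with the same permutation.
\end{cor}

Such permutations exist in each of these genera; the permutation $\pi_\star$ of \S\ref{chain} is one.

\subsection{Earlier results and the idea of the proof}

\paragraph{Surface flows.}
Previous work on the isomorphism problem has mainly produced ways of telling flows apart. Variants of Ratner's shearing property hold for typical mixing flows with saddle loops \cite{KKU}, and have been used to prove disjointness results \cite{KLU}. In the class considered here, Fr\k{a}czek, Kanigowski and Ulcigrai \cite{FKU} proved that the typical spectrum is singular and that almost every \emph{pair} of flows is spectrally disjoint. Disjointness of rescalings is studied by Berk and Ulcigrai \cite{BU}. Theorem \ref{main} shows that pairwise disjointness cannot be extended to all pairs in a set of full measure, even if each flow is allowed countably many exceptions.

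\paragraph{Interval exchanges.}
Chaika \cite{C} proved that any given ergodic transformation is disjoint from almost every IET. He asked whether a typical IET is isomorphic to no other IET with the same permutation, apart from obvious symmetries. Corollary \ref{translation} gives a negative answer for the permutations it covers.

\paragraph{Sliding a handle.}
Infinitely often, the renormalized foliation looks like a torus with nearly closed leaves, to which $g-1$ handles are attached along thin slits. Suppose the leaves fail to close by $\delta$. Moving one slit transversally by $\delta$ is a small smooth perturbation. It has the same effect on the foliation as sliding that slit once around along the leaves. So the perturbed flow is a time change of the original one, after a change of coordinates which is large only on a set of small area.

The main work is to remove this time change. The cancellations of \cite{U2} bound it uniformly over all scales of renormalization. Its averages over the $g$ tori are absorbed by the $g$-dimensional unstable space of the Kontsevich--Zorich cocycle. What is left is removed with the cohomological equation \cite{F1,MMY1,MMY2}. Repeating the operation infinitely often, in the spirit of the Anosov--Katok method \cite{AK}, preserves the measurable flow and changes the foliation. Slit constructions of the kind used here are classical; see \cite{MS}.

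\section{Background on induction and the cohomological equation}

\subsection{Sections and towers}\label{towers}

We refer to \cite{V,Y} for the facts in this subsection. Let $T=(\lambda,\pi)$ be principal, with rationally independent lengths. Then $T$ is minimal and its suspensions have no vertical saddle connections. The type of an end is the singularity on whose separatrices it lies.

An interval $J=[0,c)\subset I$ is \emph{standard} if $c$ lies on a separatrix and the arc from $c$ to the singularity avoids $(0,c)$. The intervals $I^{(n)}$ of Rauzy--Veech induction are standard. The first return map $T_J=(\lambda_J,\pi_J)$ exchanges $d$ intervals and is principal. The interval $I$ is partitioned into the \emph{floors} of the $d$ Rokhlin towers over these intervals.

Let $Z_{\alpha\beta}$ be the number of floors of tower $\beta$ in $I_\alpha$. Then
\[
Z\in GL(d,\Z),\qquad \lambda=Z\lambda_J,\qquad W_{\pi_J}=Z^TW_\pi Z.
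\]
Write $f_J$ for the sum of $f$ along the orbit up to the first return to $J$. For vectors, $\psi_J=Z^T\psi$. This map sends $H(\pi)$ onto $H(\pi_J)$ and preserves the symplectic form $\langle W\xi,W\xi'\rangle=\xi'\cdot W\xi$.

Each side of a tower lies on the separatrices of a single singularity. So each endpoint of a floor has a type, equal to the type of the corresponding end of the base. If $f$ is continuous in the interior of each $I_\alpha$, it follows that
\begin{equation}\label{bdry}
\partial_pf_J=\partial_pf.
\end{equation}
Indeed, the contributions of two floors meeting in the interior of an $I_\alpha$ cancel in the limit.

If $Z$ is the matrix of a Rauzy path starting at $\pi$, every $\lambda\in Z\R^d_+$ follows that path, and the order of the floors depends only on the path. The principal permutations of genus $g$ form a single Rauzy class, because the principal stratum is connected \cite{KZ} and all its zeros have the same order \cite{B}. We use the norm $\|Z\|=\sum|Z_{\alpha\beta}|$.

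\subsection{Hyperbolicity and coboundaries}

By Forni's theorem \cite{F2}, the accelerated cocycle $Z^T$ on $H(\pi)$ has $g$ positive and $g$ negative Lyapunov exponents. Its stable and unstable spaces $E^s$ and $E^u$ are therefore Lagrangian. The first contains the translation vector. The second, which is defined on the natural extension, contains the positive vector of heights.

For $\phi$ of class $C^2$ in the interior of each $I_\alpha$, put $\|\phi\|_2=\sup|\phi|+\sup|\phi'|+\sup|\phi''|$. We use the following result of Marmi, Moussa and Yoccoz; see \cite{MMY1} and \cite[\S3]{MMY2}.

\begin{thm}\label{mmy}
For almost every $T=(\lambda,\pi)$ there is a constant $C(T)$, depending measurably on $\lambda$, such that:
\begin{itemize}
\item[(i)] every $\xi\in E^s$ equals $u\circ T-u$ for a continuous $u$ with $\sup|u|\leq C(T)|\xi|$;
\item[(ii)] every $\phi$ with $\|\phi\|_2<\infty$ and zero boundary equals $\xi+u\circ T-u$, where $\xi\in H(\pi)$, $u$ is continuous and $|\xi|+\sup|u|\leq C(T)\|\phi\|_2$.
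\end{itemize}
\end{thm}

\section{Slides and a criterion for isomorphism}

\subsection{A condition for isomorphism}

Fix $\lambda$, $\pi$ and an admissible family. A small pair $(z,\psi)$, with $\psi\in H(\pi)$, stands for the special flow over $T_z$ under $f_z+\psi$.

\begin{defn}
The pair $(z',\psi')$ is an \emph{$\ve$-copy} of $(z,\psi)$ if $|z'-z|<\ve$, $|\psi'-\psi|<\ve$, and there is a measurable set $G\subset I_z\cap I_{z'}$ with $|I_z\setminus G|<\ve$ such that:
\begin{itemize}
\item[(i)] $T_z$ and $T_{z'}$ have the same first return map $T_G$ to $G$;
\item[(ii)] the return times of the two flows to $G$ differ by $u\circ T_G-u$, where $u$ is measurable and $|u|<\ve$.
\end{itemize}
\end{defn}

\begin{lemma}[Isomorphism criterion]\label{criterion}
Let $(z_0,\psi_0)=(0,0)$ and let $(z_{i+1},\psi_{i+1})$ be an $\ve_i$-copy of $(z_i,\psi_i)$, where $\sum\ve_i$ is sufficiently small. Let $(z,\psi)$ be the limit. If $T$ and $T_z$ are ergodic, the flows $(0,0)$ and $(z,\psi)$ are isomorphic.
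\end{lemma}

\begin{proof}
Let $G_i$ and $u_i$ be given by the definition. The set $G=\bigcap G_i$ has measure at least $|I|-\sum\ve_i>0$. All the $T_{z_i}$ have the same first return map $T_G$ to $G$. The return times $F_i$ of the flows to $G$ satisfy $F_{i+1}-F_i=u_i\circ T_G-u_i$. They therefore converge to $F_0+u\circ T_G-u$, where $u=\sum u_i$.

For almost every $x\in G$, the $T_z$-orbit of $x$ returns to $G$ and avoids the discontinuities. The translations do not depend on $i$ and the discontinuities converge. Hence the orbit of $x$ up to its first return is also its $T_{z_i}$-orbit, for all large $i$. So $T_z$ induces $T_G$ on $G$, and the limit flow has return time $\lim F_i$.

By ergodicity, both flows are special flows over $T_G$. Their roofs are cohomologous, so they are isomorphic.
\end{proof}

\subsection{A torus with handles}\label{chain}

Put $k=g-1\geq2$. Divide an interval into consecutive blocks $Y_1,C_1,\dots,Y_k,C_k$, with $|Y_j|=a_j+b_j$ and $|C_j|=w_j$. In coordinates starting at the left end of each block, subdivide them as follows:
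\begin{align*}
Y_j&:\quad K_j=[0,s_j),\quad A_j=[s_j,a_j),\quad B_j=[a_j,a_j+b_j),\\
C_j&:\quad K_j'=[0,s_j),\quad M_j=[s_j,w_j-\delta),\quad D_j=[w_j-\delta,w_j).
\end{align*}
Let $\sigma$ exchange $K_j$ with $K_j'$ for each $j$. Let $R_0$ act on $Y_j$ as the rotation exchanging $[0,a_j)$ and $B_j$. On $C_1\cup\dots\cup C_k$, regarded as one circle of length $w=\sum w_j$, let $R_0$ be the rotation by $\delta$. Set $R=R_0\circ\sigma$. This is an exchange of $4k+1=d$ intervals:
\[
\begin{array}{l|l|l}
\text{interval}&\text{length}&\text{translation}\\ \hline
K_1& s_1& a_1+b_1+\delta\\
A_j& a_j-s_j& b_j\\
B_j\cup K_j'& b_j+s_j& -a_j\\
M_j& w_j-s_j-\delta&\delta\\
D_{j-1}\cup K_j\quad(j\geq2)&\delta+s_j& a_j+b_j+\delta\\
D_k&\delta&\delta-w-\sum_{j\geq2}(a_j+b_j)
\end{array}
\]
Denote its permutation by $\pi_\star$. The parameters $(a_j,b_j,s_j,w_j,\delta)$ are unimodular linear coordinates on the space of lengths. The image of the last interval precedes the image of the first, so $\pi_\star$ is irreducible.

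Matching the one-sided limits of $R$ at its discontinuities gives $2k$ singularities, each with two discontinuities:
\begin{itemize}
\item $p_j^+$ corresponds to the right endpoints of $K_j$ and $K_j'$;
\item $p_j^-$ corresponds to the left endpoints of $B_j$ and $D_{j-1}$, with indices modulo $k$.
\end{itemize}
Both endpoints of the whole interval have type $p_1^-$. Thus $\pi_\star$ is principal of genus $g$, and constants have zero boundary. We call $\Sigma_j=\{p_j^+,p_j^-\}$ the $j$th \emph{handle}. We will use the following observation.
\begin{equation}\label{ends}
\parbox{0.85\textwidth}{The left end of $M_j$ belongs to $\Sigma_j$ and its right end to $\Sigma_{j+1}$. Every other interval of $R$ has both ends in the same handle.}
\end{equation}

Write $\chi\in H(\pi_\star)$ as $W_{\pi_\star}\dot\lambda$, and mark the parameters of $\dot\lambda\in\R^d$ with dots. The table gives
\begin{equation}\label{form}
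\langle\chi,\chi'\rangle=\sum_j(\dot a_j'\dot b_j-\dot b_j'\dot a_j)+\dot w'\dot\delta-\dot\delta'\dot w.
\end{equation}
So $(\dot a_j,\dot b_j,\dot w,\dot\delta)$ are symplectic coordinates on $H(\pi_\star)$. The values of $\chi$ on $A_j$, $B_j$ and $M_j$ are $\dot b_j$, $-\dot a_j$ and $\dot\delta$. For non-zero $v_1,\dots,v_k\in\R^2$ put
\[
L(v_1,\dots,v_k)=\{\dot\delta=0,\ (\dot a_j,\dot b_j)\in\R v_j\text{ for all }j\}.
\]
The next lemma is a variant of Arnold's lemma on coordinate Lagrangian subspaces.

\begin{lemma}\label{lagr}
Let $E$ be a Lagrangian subspace on which $\dot\delta$ does not vanish identically. Given two independent vectors of $\R^2$, one can choose each $v_j$ among these two so that $E\cap L(v_1,\dots,v_k)=0$.
\end{lemma}

\begin{proof}
Let $L_0$ be the $\dot w$-axis. By (\ref{form}) it is not orthogonal to $E$, so $L_0\cap E=0$. Suppose that $L_{j-1}=L_0\oplus\R v_1\oplus\dots\oplus\R v_{j-1}$ meets $E$ trivially. It is isotropic and orthogonal to the $(\dot a_j,\dot b_j)$-plane. If this plane were contained in $L_{j-1}+E$, then $E$ would contain two vectors with non-zero product. So the plane meets $L_{j-1}+E$ in at most a line, and we choose $v_j$ outside it.
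\end{proof}

Put $\mathsf A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, with eigenvalues $\kappa^{\pm1}$, $\kappa>1$, and eigenvectors $e_\pm$. Put $\mathcal U=\{\mathrm{Id},\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)\}$.

\subsection{The core of the construction}\label{core}

A \emph{core parameter} is a positive vector $x=(a_j^*,b_j^*,s_j,\zeta_j,\delta)$ with $s_j<\min(\delta,a_j^*)$ and $\zeta_j<\delta$. Given non-negative matrices $\mathsf B_j\in SL(2,\Z)$ and integers $q_j\geq3$, define $R$ by
\begin{equation}\label{expand}
\binom{a_j}{b_j}=\mathsf B_j\binom{a_j^*}{b_j^*},\qquad w_j=q_j\delta+\zeta_j.
\end{equation}

\begin{lemma}\label{samecore}
The first return map $T^*$ of $R$ to $I^*=K_1$ depends on $x$ only, and not on the $\mathsf B_j$ or the $q_j$.
\end{lemma}

\begin{proof}
Let $Y_j^*=[0,a_j^*+b_j^*)\subset Y_j$ and $C_j^*=[0,\delta)\subset C_j$. Their union contains the support of $\sigma$. So the return map of $R$ to this union is $R^*=R_0^*\circ\sigma$, where $R_0^*$ is the return map of $R_0$. By the Euclidean algorithm, $R_0^*$ acts on $Y_j^*$ as the exchange of two intervals of lengths $a_j^*,b_j^*$. It maps $C_j^*$ to $C_{j+1}^*$ by $y\mapsto y-\zeta_j\bmod\delta$. Thus $R^*$ depends only on $x$, and so does its return map to $K_1$.
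\end{proof}

Fix a core parameter with rationally independent coordinates and $\delta=1$. The interval $K_1$ is standard, since its right endpoint is a discontinuity of $R$. So $T^*$ has a principal permutation $\pi^*$. On a neighbourhood of this parameter, $\pi^*$ and the $R^*$-itineraries of the intervals of $T^*$ are constant. The lengths of $T^*$ are then an invertible linear function of $x$.

As in \S\ref{chain}, this gives coordinates $(\dot a_j^*,\dot b_j^*,\dot\zeta,\dot\delta)$ on $H(\pi^*)$, where $\zeta=\sum\zeta_j$. They do not depend on the $\mathsf B_j$ or the $q_j$. Summing a translation vector along the towers gives the translation vector of the return map. Hence the map $\chi\mapsto\chi^*:=\chi_{I^*}$ preserves $\dot\delta$ and is given by
\begin{equation}\label{starmap}
\binom{\dot a_j^*}{\dot b_j^*}=\mathsf B_j^{-1}\binom{\dot a_j}{\dot b_j},\qquad
\dot\zeta=\dot w-\Big(\sum_jq_j\Big)\dot\delta.
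\end{equation}
In particular, the symplectic form is again (\ref{form}) in these coordinates.

The stable space $E^s$ of $T^*$ contains the translation vector, for which $\dot\delta=\delta\neq0$. By Lemma \ref{lagr} we can fix matrices $V_j\in\mathcal U$ and a compact subset $\cX$ of our neighbourhood, of positive measure in $\{\delta=1\}$, such that on $\cX$:
\begin{itemize}
\item[(X1)] Theorem \ref{mmy} holds for $T^*$ with a uniform constant;
\item[(X2)] $E^s$ is uniformly transverse to $L^+=L(V_1^{-1}e_-,\dots,V_k^{-1}e_-)\subset H(\pi^*)$.
\end{itemize}

\subsection{Good induction times}

We next select the times at which the configuration of \S\ref{chain} will be used. Conditions (G1) and (G2) below are of the kind introduced in \cite{U2}.

\begin{lemma}\label{goodlemma}
There are matrices $U_j\in\mathcal U$ and positive constants $C_0,\overline D,c_0,c_1,c_2$ with the following property. Put $\vartheta=1-e^{-\overline D}$. Then $\vartheta\geq1/2$, $e^{c_0}<\vartheta^{-1/2}$ and $c_0<c_2$. For almost every $\lambda$, infinitely many initial segments of the Rauzy path of $(\lambda,\pi)$ end at $\pi_\star$ and can be cut into $N\geq2$ blocks, with total matrix $Z=P_N\cdots P_1$, so that the following hold for $Z_r=P_r\cdots P_1$.
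\begin{itemize}
\item[(G1)] For $r<N$, the matrix $P_r$ is positive and $P_r\R^d_+$ has diameter at most $\overline D$ in the Hilbert metric.
\item[(G2)] For $r\leq N$, we have $\|P_r\|\leq C_0e^{c_0r}$ and $\|Z_r\|\leq C_0e^{c_1r}$.
\item[(G3)] Let $L^-=L(U_1e_+,\dots,U_ke_+)$. There is a $g$-dimensional subspace $E\subset H(\pi_\star)$ such that, for $\chi\in E$ and $r\leq N$,
\[
|(Z_r^T)^{-1}\chi|\leq C_0e^{-c_2r}|\chi|,\qquad |\chi|\leq C_0\dist(\chi,L^-).
\]
\end{itemize}
\end{lemma}

Note that $P_1$ is the most recent block. We call a finite path with these properties \emph{good}. This is a condition on the path alone.

\begin{proof}
Induce the natural extension of Rauzy--Veech induction on a relatively compact section with permutation $\pi_\star$, chosen so that all return matrices satisfy (G1); see \cite[\S4.1.1]{U2}. Enlarge $\overline D$ so that $\vartheta\geq1/2$. The induced system is ergodic for a finite measure, and its cocycle is integrable \cite{V,Zo}.

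Let $P_1,P_2,\dots$ be the backward return matrices of a point of the section. By the theorems of Birkhoff, Oseledets and Forni, there are $c_1,c_2>0$ such that, almost everywhere,
\[
\tfrac1r\log\|P_r\|\to0,\qquad \tfrac1r\log\|Z_r\|\to c_1/2,\qquad
\tfrac1r\log\|(Z_r^T)^{-1}|_{E^u}\|\to-3c_2.
\]
Choose $c_0$ with $e^{c_0}<\vartheta^{-1/2}$ and $dc_0<c_2$. Since $E^u$ contains a positive vector, $\dot\delta$ does not vanish on it. So Lemma \ref{lagr} makes $E^u$ transverse to $L^-$ for one of the finitely many choices of the $U_j$. Hence there is a set of positive measure on which the $U_j$ are fixed and (G2), (G3) hold for all $r$ with one constant, with $E=E^u$ and with $2c_2$ in place of $c_2$.

Almost every $\lambda$ has a lift that visits this set infinitely often. For the path leading to such a visit, the oldest block is only a terminal part of a return block. Its norm is at most that of the full block, and its inverse has norm $O(e^{dc_0N})$. Since $dc_0<c_2$, the conditions also hold for $r=N$ after $C_0$ is enlarged.
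\end{proof}

\subsection{Construction of slides}

Fix integers $m_0\geq1$ and $m\geq m_0+4$. Put
\[
m_1=m,\qquad m_j=m-m_0\ \ (j\geq2),\qquad q=\lfloor\kappa^{m-m_0}\rfloor.
\]
Let $x$ be a positive multiple of an element of $\cX$. Let $\lambda_\star(x)$ be the length vector given by (\ref{expand}) with
\[
\mathsf B_j=U_j\mathsf A^{m_j}V_j,\qquad q_j=q.
\]
Define $\lambda_\star'(x)$ in the same way, except that $q_1=q+1$ and $q_2=q-1$.

\begin{defn}
We call $\lambda'$ an \emph{$(m_0,m)$-slide} of $\lambda$ if $\lambda=Z\lambda_\star(x)$ and $\lambda'=Z\lambda'_\star(x)$, where $Z$ is the matrix of a good path starting at $\pi$.
\end{defn}

The vector $\lambda_\star'$ is obtained from $\lambda_\star$ by adding $\delta=|D_k|$ to $|M_1|$ and subtracting it from $|M_2|$. So, for a fixed path, the map $\lambda\mapsto\lambda'$ is the restriction of an element of $SL(d,\Z)$. By (\ref{ends}) and \S\ref{towers}, it can also be described as follows.
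\begin{equation}\label{moves}
\parbox{0.85\textwidth}{A slide moves by $\delta$ every endpoint of a floor whose type is in $\Sigma_2$, and fixes all the others, including the left endpoint of $I$.}
\end{equation}
In particular $0<|\lambda'-\lambda|\leq d\delta$.

\begin{lemma}\label{recurrence}
Every measurable $\cA\subset\R^d_+$ has a subset $\cA'$ of full measure such that each $\lambda\in\cA'$ has an $(m_0,m)$-slide in $\cA'$, for all $m_0,m$.
\end{lemma}

\begin{proof}
Fix $m_0,m$. By (G1) and (G2), the column sums of a good matrix $Z$ have ratios bounded by $\|P_1\|\leq C_0e^{c_0}$. Hence the cone on which its slide is defined occupies a proportion at least $c>0$ of $Z\R^d_+$, where $c$ does not depend on the path.

Suppose that the set $\mathcal B$ of points of $\cA$ with no slide in $\cA$ has positive measure, and let $\eta=c/10$. Apply the Lebesgue density theorem along rays. It gives a bounded interval $J$ and a set of directions of positive measure in each of which $\mathcal B$ fills a proportion at least $1-\eta$ of $\{|\lambda|\in J\}$.

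The partitions of the simplex of directions by Rauzy paths generate its Borel sets modulo null sets. By martingale convergence and Lemma \ref{goodlemma}, there are arbitrarily long good paths for which $\mathcal B$ fills a proportion at least $1-2\eta$ of
\[
\mathcal C=\{\lambda\in Z\R^d_+:|\lambda|\in J\}.
\]
The slide preserves measure and takes values in $Z\R^d_+$. Its displacement tends to zero as the path grows. So it maps a subset of $\mathcal C$ of proportion $c-o(1)$ into $\mathcal C$. Since $c>4\eta$, it maps some point of $\mathcal B$ into $\mathcal B$, a contradiction.

Finally, remove from $\cA$ the $SL(d,\Z)$-orbits of these countably many null sets $\mathcal B$.
\end{proof}

The main estimate of the paper is the following.

\begin{prop}\label{copy}
Fix an admissible family. For every $\ve>0$ there are $m_0,m$ such that the following holds for all $(z,\psi)$ in a fixed neighbourhood of zero. If $\lambda(z)$ is rationally independent and $\lambda'$ is an $(m_0,m)$-slide of it, then $(z,\psi)$ has an $\ve$-copy $(z',\psi')$ with $\lambda(z')=\lambda'$. If $f_z=h\in H(\pi)$, one can take $\psi'=\psi$ and $u=0$.
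\end{prop}

\section{Bounds on Birkhoff sums and removal of the time change}

In this section $z$ is small and $T_z$ follows a good path of length $n$. We write $\lambda$ for $\lambda(z)$ and $\ell=|I^{(n)}|$. Constants do not depend on $z$ or on the path. By a \emph{segment} we mean an initial part of the orbit of a point of $I^{(n)}$, before its first return to $I^{(n)}$.

\subsection{Deviations}

The next two lemmas adapt the estimates of \cite[\S4]{U2}. We prove them because we need them for every length vector following the path, however degenerate the induced IET may be.

\begin{lemma}\label{dev}
There are $C$ and $\beta\in(0,1)$ such that, for every segment $O$ and every interval $J\subset I_z$, the density $\varrho_O=\#O/|\lambda|$ satisfies
\[
\varrho_O\leq C/\ell,\qquad
\big|\#(O\cap J)-\varrho_O|J|\big|\leq C(1+|J|/\ell)^{1-\beta}.
\]
Moreover, for $\chi\in E$, the sum of $(Z^T)^{-1}\chi$ over $O$ is at most $C|\chi|$ in absolute value.
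\end{lemma}

\begin{proof}
Call \emph{level $r$} the stage of induction with lengths $\lambda^{[r]}=Z_r\lambda^{(n)}$. Put $\ell_r=|\lambda^{[r]}|$, so that $\ell_0=\ell$. For $1\leq r<N$, positivity of $P_r$ gives $\lambda^{[r]}_\alpha\geq\ell_{r-1}\geq d^{r-1}\ell$. Hence towers of level $r$ have height at most $|\lambda|/\ell_{r-1}$.

For any $r\leq N$, we can cut $O$ into at most $\|P_i\|$ complete passages through towers of level $i$, for $i=1,\dots,r$, and a remainder inside a tower of level $r$. Taking $r=1$ gives the bound on $\varrho_O$. Taking $r=N$ gives the last assertion, by (G2), (G3) and $c_0<c_2$.

Let $F$ be a floor of level $r$, with $1\leq r<N$, and let $O'$ be a complete passage of level $i<r$. The numbers of its visits to the intervals of level $r$ form a column of $P_r\cdots P_{i+1}$. Each factor contracts the Hilbert metric by $\vartheta$. So this column is proportional to $\lambda^{[r]}$, up to relative errors $O(\vartheta^{r-i})$. Pairing with the heights of level $r$ identifies the factor, and gives
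\[
\#(O'\cap F)=\varrho_{O'}|F|\,\big(1+O(\vartheta^{r-i})\big),\qquad \varrho_{O'}\leq1/\ell_{i-1}.
\]
For a passage of level $r$, or for the remainder, both $\#(O'\cap F)$ and $\varrho_{O'}|F|$ are at most $|F|/\ell_{r-1}$. Since $d\geq9$ and $e^{c_0}/\vartheta<3$, summing gives
\begin{equation}\label{floor}
\big|\#(O\cap F)-\varrho_O|F|\big|\leq C\frac{|F|}{\ell}\sum_{i\leq r}e^{c_0i}\vartheta^{r-i}d^{-i}\leq C\vartheta^r\frac{|F|}{\ell}.
\end{equation}

Decompose $J$ into maximal floors of levels $N-1,\dots,1$. At most $2\|P_{r+1}\|$ floors of level $r$ occur. What is left lies in two floors of level $1$ and contributes $O(1)$. For a floor $F\subset J$ of level $r$, (G2) gives
\[
|F|/\ell\leq(|J|/\ell)^{1-\beta}(C_0e^{c_1r})^\beta.
\]
Choose $\beta$ with $e^{c_1\beta}\leq\vartheta^{-1/2}$. By (\ref{floor}), the floors contribute at most $C(|J|/\ell)^{1-\beta}\sum_r(e^{c_0}\vartheta^{1/2})^r$, and the series converges.
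\end{proof}

\subsection{Cancellations at each saddle}

For $\Sigma'\subset\Sigma$, let $\phi_{\Sigma'}$ be the sum of those terms $\tau_v$ in Definition \ref{adm}(i) for which $p(v)\in\Sigma'$.

\begin{lemma}\label{cancel}
If a segment $O$ stays at distance at least $\eta\ell$ from the ends with type in $\Sigma'$, then
\[
\Big|\sum_{x\in O}\phi_{\Sigma'}^{(r)}(x)\Big|\leq C_\eta\,\ell^{-r},\qquad r=1,2,3.
\]
\end{lemma}

\begin{proof}
Let $v$ be such an end, and let $t_i$ be the distances to $v$ of the points of $O$ in its interval. By Lemma \ref{dev}, the number of $t_i\leq t$ is $\varrho_Ot+O((1+t/\ell)^{1-\beta})$. Integration by parts, starting from $t=\eta\ell$, gives
\[
\sum t_i^{-1}=\varrho_O\log(1/\ell)+O_\eta(\ell^{-1}),\qquad
\sum t_i^{-1/2}=O_\eta(\ell^{-1}),
\]
and $\sum t_i^{-r}=O_\eta(\ell^{-r})$ for $r=2,3$. The last bound settles the cases $r=2,3$. For $r=1$, the logarithmic term has coefficient $-\sum\sgn v\cdot C_v$, which vanishes by (\ref{sym}).
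\end{proof}

\subsection{Proof of Proposition \ref{copy}}

Let $R$ be the return map of $T_z$ to $I^{(n)}$, with lengths $\lambda_\star(x)$. By (\ref{moves}), $\lambda'=\lambda(z')$ with $z'=z+\delta\,\mathbf 1_{\Sigma_2}$. Let $R'$ be the return map of $T_{z'}$ to the same interval $I^{(n)}$.

Put $\Lambda=\kappa^m$. Then $\ell\asymp\Lambda\delta$, so $|z'-z|=O(1/\Lambda)$. \emph{Inside $I^{(n)}$ we measure lengths in units of $\delta$.} In these units $|Y_1|\asymp\Lambda$, while the other blocks have length $\asymp\kappa^{-m_0}\Lambda$.

\paragraph{Step 1: the common section.}
Let $G$ consist of $I^*=K_1$ and of the parts of the towers lying over $Y_1\setminus K_1$. These floors do not move. An orbit leaves $G$ only through $K_1$, and comes back to $Y_1$ at a point determined by the map $R^*$ of Lemma \ref{samecore}. So $T_z$ and $T_{z'}$ have the same return map $T_G$ to $G$, and the same return map $T^*$ to $I^*$.

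The towers have height $O(1/\ell)$, so $|I_z\setminus G|\leq C\kappa^{-m_0}$. We fix $m_0$ so that this is less than $\ve$. From now on constants may depend on $m_0$. The symbol $o(1)$ refers to $m\to\infty$, uniformly in the path, in $x$ and in $(z,\psi)$.

\paragraph{Step 2: return times to $I^{(n)}$.}
Let $F$ and $\widetilde F$ be the return times to $I^{(n)}$ of the flows $(z,\psi)$ and $(z',\psi)$. Let $y_1,y_2$ be the midpoints of $M_1,M_2$. Define
\begin{align*}
\Delta_{\rm out}(y)&=\widetilde F(y)-F(y)&&\text{for }y\notin[y_1+q/4,\,y_2-q/4],\\
\Delta_{\rm in}(y)&=\widetilde F(y+1)-F(y)&&\text{for }y\in[y_1-q/4,\,y_2+q/4].
\end{align*}
We claim that on each interval of $R$, wherever these functions are defined,
\begin{equation}\label{Delta}
|\Delta_{\rm out}^{(r)}|,\ |\Delta_{\rm in}^{(r)}|\leq C\Lambda^{-r-1},\qquad r=0,1,2.
\end{equation}

Put $z(t)=z+t(z'-z)$ for $0\leq t\leq1$. All the $T_{z(t)}$ follow the given path. Let $y$ be in the domain of $\Delta_{\rm out}$. By (\ref{moves}), its orbit $O$ along the tower does not depend on $t$.

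This orbit stays at distance at least $q\delta/5\geq\eta\ell$ from every end with type in $\Sigma_2$. To see this, move along $I$ from a point of $O$ towards such an end. If we leave the floor of that point through an endpoint with type in $\Sigma_2$, the floor lies over $M_1$ or $M_2$, and the bound follows from the position of $y$. Otherwise we must cross a whole floor having exactly one endpoint with type in $\Sigma_2$. By (\ref{ends}), that floor lies over $M_1$ or $M_2$, and the bound follows from its length.

By Definition \ref{adm}(i),
\[
\tfrac{d}{dt}f_{z(t)}(x)=-\delta\,\phi_{\Sigma_2}'(x)+\delta\,e(x,t),
\]
where $e$ is bounded together with its derivatives on each interval. Sum over $O$, integrate in $t$ and apply Lemma \ref{cancel}. Each derivative in $y$ brings a further factor $\delta$, and $\delta/\ell\asymp1/\Lambda$. This proves (\ref{Delta}) for $\Delta_{\rm out}$. The same argument gives the following.
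\begin{equation}\label{partial}
\text{The sum of $f_{z'}-f_z$ over any initial part of $O$ is $O(1/\Lambda)$.}
\end{equation}

For $\Delta_{\rm in}$, the orbit moves by $t\delta$, together with the ends with type in $\Sigma_2$. It stays at distance at least $\eta\ell$ from the other ends, for the same reason as above. The same proof applies with $\phi'_{\Sigma\setminus\Sigma_2}$ in place of $-\phi'_{\Sigma_2}$.

Finally, orbits starting within distance $2$ of $y_1$ or $y_2$ stay away from all the ends. Lemma \ref{cancel} with $\Sigma'=\Sigma$ gives constants $Q_1,Q_2$ such that
\begin{equation}\label{cut}
|\widetilde F-Q_j|+|\widetilde F'|+|\widetilde F''|\leq C/\Lambda\quad\text{on }[y_j-2,y_j+2].
\end{equation}

\paragraph{Step 3: return times to $I^*$.}
Let $\Gamma$ be the return time to $I^*$ of the flow $(z',\psi)$ minus that of $(z,\psi)$. By (\ref{bdry}) and Definition \ref{adm}(ii), $\Gamma$ has zero boundary for $T^*$. By Definition \ref{adm}(iii), and because $\psi$ is orthogonal to $\lambda'-\lambda$, we have $\int_{I^*}\Gamma=0$.

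Follow the $R$-orbit of $y\in I^*$ until it returns to $I^*$. It crosses $C_1,\dots,C_k$ in cyclic order, each the same number $\nu(y)\geq1$ of times. Between crossings it may follow the rotation in one of the $Y_j$. The $R^*$-itineraries are fixed on $\cX$. So the number of crossings and of such excursions is bounded, and the orbit has $O(\Lambda)$ points.

Both $R$ and $R'$ translate by $1$ on $M_1$ and $M_2$. Hence the $R'$-orbit of $y$ is obtained from its $R$-orbit as follows. Add $1$ to every point in $[y_1,y_2)$, insert one point at each crossing of $y_1$, and delete one repeated point at each crossing of $y_2$. Put $\Delta=\Delta_{\rm in}$ on $[y_1,y_2)$ and $\Delta=\Delta_{\rm out}$ elsewhere. Then
\begin{equation}\label{Gamma}
\Gamma(y)=\sum_i\Delta(R^iy)+\sum_{\rm inserted}\widetilde F-\sum_{\rm deleted}\widetilde F.
\end{equation}
Both $\Delta_{\rm in}$ and $\Delta_{\rm out}$ are defined near $y_1$ and $y_2$. So, when $y$ varies slightly, we may keep fixed the indices at which we switch between them, and differentiate (\ref{Gamma}). By (\ref{Delta}) and (\ref{cut}), on each interval of $T^*$,
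\begin{equation}\label{Gammader}
|\Gamma'|+|\Gamma''|\leq C/\Lambda.
\end{equation}
Also $\Gamma=\nu\cdot(Q_1-Q_2)+O(1)$. Since $\int\Gamma=0$ and $\nu\geq1$, we get $Q_1-Q_2=O(1)$.

\paragraph{Step 4: absorbing the averages.}
Let $\phi$ be a function on $I^{(n)}$ whose supremum norm and total variation are $O(1/\Lambda)$. By (\ref{Delta}), $\Delta$ is such a function. Let $\overline\phi_j$ be the mean of $\phi$ on $Y_j$, and $\overline\phi_0$ its mean on $\bigcup C_j$.

The direction of $(a_j,b_j)$ converges to that of $U_je_+$. So the rotation number on $Y_j$ converges to an irrational number. Given $\eta>0$, there is therefore an $n_0$ such that, for large $m$, all orbit pieces of length $n_0$ have discrepancy less than $\eta$. Cutting into such pieces and using Koksma's inequality, we obtain
\begin{equation}\label{equi}
\sum_{i<n'}\phi(R_0^iy)=n'\overline\phi_j+o(1)\qquad\text{for }y\in Y_j,\ n'=O(\Lambda).
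\end{equation}
The sum of $\phi$ over one crossing of $C_j$ is $\int_{C_j}\phi+O(1/\Lambda)$. Let $\nu_j(y)$ be the number of points in $Y_j$ of the return orbit of $y\in I^*$. Then
\begin{equation}\label{means}
\phi_{I^*}(y)=\nu(y)\,w\,\overline\phi_0+\sum_{j=1}^k\nu_j(y)\,\overline\phi_j+o(1).
\end{equation}

For $\chi\in H(\pi_\star)$, the $g$ means are
\[
\overline\chi_0=\dot\delta+O(|\chi|/\Lambda),\qquad
\overline\chi_j=\frac{a_j\dot b_j-b_j\dot a_j}{a_j+b_j}+O(|\chi|/\Lambda).
\]
As $m\to\infty$, the linear map $\chi\mapsto(\overline\chi_0,\dots,\overline\chi_k)$ converges to a map with kernel $L^-$. By (G3), for large $m$ its restriction to $E$ is an isomorphism onto $\R^g$ with bounded inverse. So there is $\chi\in E$, with $|\chi|=O(1/\Lambda)$, such that
\[
\overline\chi_0=\overline\Delta_0+(Q_1-Q_2)/w,\qquad \overline\chi_j=\overline\Delta_j\quad(1\leq j\leq k).
\]
Now (\ref{cut}), (\ref{Gamma}), (\ref{Gammader}) and (\ref{means}) give $\|\Gamma-\chi^*\|_2=o(1)$. This function has zero boundary. By (X1),
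\begin{equation}\label{first}
\Gamma-\chi^*=\xi+u_1\circ T^*-u_1,\qquad \xi\in H(\pi^*),\quad|\xi|+\sup|u_1|=o(1).
\end{equation}

\paragraph{Step 5: removing the last obstruction.}
We claim that, for large $m$,
\begin{equation}\label{transv}
c\Lambda|\upsilon|\leq\dist(\upsilon^*,E^s)\leq|\upsilon^*|\leq C\Lambda|\upsilon|\qquad\text{for all }\upsilon\in E.
\end{equation}
Write the coordinates $(\dot a_j,\dot b_j)$ of $\upsilon$ as $U_j(\alpha_je_++\beta_je_-)$. By (\ref{starmap}), the coordinates of $\upsilon^*$ are
\[
V_j^{-1}(\kappa^{-m_j}\alpha_je_++\kappa^{m_j}\beta_je_-),\qquad \dot w-kq\dot\delta,\qquad\dot\delta.
\]
By (G3), $|\dot\delta|+\sum|\beta_j|\geq c|\upsilon|$. So $|\upsilon^*|\asymp\Lambda|\upsilon|$, while $\dist(\upsilon^*,L^+)=O(|\upsilon|)$. The claim follows from (X2).

Both $E$ and $E^s$ have dimension $g$. By (\ref{transv}) we can therefore write $\xi=\upsilon^*+\xi^s$, with $\upsilon\in E$, $\xi^s\in E^s$ and $\Lambda|\upsilon|+|\xi^s|=o(1)$. Applying (X1) to $\xi^s$ in (\ref{first}) gives
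\begin{equation}\label{second}
\Gamma-(\chi+\upsilon)^*=u^*\circ T^*-u^*,\qquad\sup|u^*|=o(1).
\end{equation}
Set
\[
\psi'=\psi-(Z^T)^{-1}(\chi+\upsilon)\in H(\pi).
\]
By (G3), $|\psi'-\psi|=O(1/\Lambda)$. The left side of (\ref{second}) is the difference of the return times to $I^*$ of the flows $(z',\psi')$ and $(z,\psi)$.

\paragraph{Step 6: the transfer function on $G$.}
For $x\in G$, let $\overline x$ be the first point of its forward orbit in $I^*$, with $\overline x=x$ if $x\in I^*$. The orbit from $x$ to $\overline x$ stays in $G$ and is the same for both IETs. Let $t(x)$ be its duration for $(z',\psi')$ minus its duration for $(z,\psi)$.

This orbit consists of a final part of a tower, followed by $O(\Lambda)$ complete towers over an orbit of the rotation of $Y_1$. The first part contributes $O(1/\Lambda)$ to $t(x)$, by (\ref{partial}) and the last assertion of Lemma \ref{dev}. The rest contributes a Birkhoff sum of $\Delta-\chi-\upsilon$. The mean of this function on $Y_1$ is $-\overline\upsilon_1=o(1/\Lambda)$. By (\ref{equi}), $t(x)=o(1)$.

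Put $u(x)=u^*(\overline x)-t(x)$, so that $\sup|u|=o(1)$. The return times of the two flows to $G$ differ by $u\circ T_G-u$. This holds on $G\setminus I^*$ by the definition of $t$, and on $I^*$ by (\ref{second}). Thus $(z',\psi')$ is an $\ve$-copy of $(z,\psi)$ when $m$ is large.

If $f_z=h\in H(\pi)$, then $\Delta=0$ and $\Gamma=\nu\cdot(Q_1-Q_2)$. Since $\int\Gamma=0$, we get $\Gamma=0$. So $\psi'=\psi$ and $u=0$ work. \qed

\subsection{Proof of Theorem \ref{special}}

Almost every $\lambda$ is rationally independent and gives a uniquely ergodic IET \cite{M,V}. By inner regularity, we may assume that $\cA$ is compact and consists of such vectors. Let $\lambda$ belong to the set $\cA'$ of Lemma \ref{recurrence}. This set does not depend on the roof.

We build a binary tree of pairs $(z,\psi)$ with $\lambda(z)\in\cA'$, starting from $(0,0)$. Choose $\ve_0<\ve/2$ small. A vertex of generation $i$ has two children. The first is the same pair. The second is an $\ve_i$-copy $(z',\psi')$ with $z'\neq z$, given by Lemma \ref{recurrence} and Proposition \ref{copy}. We then choose $\ve_{i+1}$ smaller than a quarter of each of the finitely many displacements $|z'-z|$ used so far.

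Every branch converges, and its limit satisfies $\lambda(z)\in\cA$ because $\cA$ is closed. By Lemma \ref{criterion}, the limit flow is isomorphic to the original one. If two branches separate with a displacement of size $\rho$, each of them moves by at most $\rho/3$ afterwards. So different branches have different limits $z$.

If $f_z=h$, all the $\psi$ and $u$ vanish. If $h=(1,\dots,1)$, the proof of Lemma \ref{criterion} shows that $T$ and $T_z$ have the same induced map on $G$ and the same return times to $G$. Hence they are isomorphic. \qed

\section{From surface flows to special flows}\label{reduction}

Let $(\omega,\Omega)$ have only simple saddles and no saddle connections. Choose a transversal arc $I$ whose endpoints are joined to saddles by separatrix arcs avoiding the interior of $I$. In the coordinate given by $\omega$, the return map is an IET $(\lambda,\pi)$ with $\pi$ principal of genus $g$; see \cite[\S5]{U2}. The lengths $\lambda_\alpha$ are the periods of $\omega$ on a basis of $H_1(S,\Sigma;\Z)$.

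Choose functions $\rho_p$ equal to $1$ near $p\in\Sigma$, supported in small disjoint discs away from $I$, and put
\[
\omega_z=\omega+\sum_pz_p\,d\rho_p.
\]
For small $z$, this form has the same zeros and the same absolute periods as $\omega$. Outside the discs, the separatrices of $p$ are displaced by $z_p$. After we move the endpoints of $I$ accordingly along a slightly longer transversal, the return map of $(\omega_z,\Omega)$ is $T_z$. Let $f_z$ be the return time. The local computation below is classical; compare \cite{A,FU}.

\begin{lemma}\label{isadm}
The family $f_z$ is admissible.
\end{lemma}

\begin{proof}
Near $p$ the flow does not depend on $z$. Choose coordinates in which $\omega=d(xy)$ and $\Omega=V\,dx\wedge dy$ with $V>0$. At level $|xy|=t$, the time spent in a quadrant of a small square $|x|,|y|\leq r$ is
\[
\tau(t)=\int_{\sqrt t}^rV(\pm x,\pm t/x)\,\frac{dx}x+\int_{\sqrt t}^rV(\pm t/y,\pm y)\,\frac{dy}y.
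\]
Differentiation gives the bounds in Definition \ref{adm}(i), with $C_v=V(0,0)$. If the orbits starting near the end $v$ cross such a quadrant before returning, let $\tau_v$ be $\tau$ multiplied by a cutoff function. Otherwise let $\tau_v=0$. The rest of the return time is smooth in $(x,z)$. This proves (i).

The formula also shows that
\[
\tau(t)=-V(0,0)\log t+c_{\rm in}+c_{\rm out}+o(1).
\]
Here $c_{\rm in}$ depends only on the incoming separatrix of the quadrant, and $c_{\rm out}$ only on the outgoing one. Consider the return orbits starting near the ends of type $p$. In the limit, they run exactly once along each side of each of the four separatrix arcs joining $p$ to the interior of $I_z$. Two of the four quadrants correspond to left ends and two to right ends. So all terms cancel in the signed sum, which proves (ii).

Finally, $\int f_z=\int_S\Omega$, which is (iii).
\end{proof}

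Close up the return orbits of the intervals $I_\alpha$ along $I$. The periods on these loops identify $H^1(S;\R)$ with $H(\pi)$ \cite{V,Y}. Choose closed forms $\widehat\psi$, depending linearly on $\psi\in H(\pi)$, which represent these classes and vanish near the transversal and near the discs. Put
\[
\Omega_\psi=\Omega+\widehat\psi\wedge\omega=\Omega+\widehat\psi\wedge\omega_z.
\]
For small $\psi$ this is an area form. If $X$ generates $(\omega_z,\Omega)$, then $X/(1+\widehat\psi(X))$ generates $(\omega_z,\Omega_\psi)$. Hence $(\omega_z,\Omega_\psi)$ is the special flow over $T_z$ under $f_z+\psi$.

\begin{proof}[Proof of Theorem \ref{main}]
There are countably many possibilities for $\pi$ and for the basis of $H_1(S,\Sigma;\Z)$. For each of them, consider the length vectors that correspond to classes in $\cA$, are rationally independent and give uniquely ergodic IETs. Apply Theorem \ref{special} to this set. Let $\mathcal N$ be the union of all the null sets discarded in this way.

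Let $(\omega,\Omega)$ be as in the statement. Lemma \ref{isadm} and Theorem \ref{special} give continuum many flows $(\omega_z,\Omega_\psi)$, as close to $(\omega,\Omega)$ as we wish, which satisfy (a) and (c). They have distinct period classes $[\omega_z]$ and uniquely ergodic foliations.

Suppose that a homeomorphism $\Phi$ carries the orbits of $\omega_z$ onto those of $\omega_{z'}$. It preserves $\Sigma$. By unique ergodicity, it pulls back the transverse measure of $\omega_{z'}$ to a multiple of that of $\omega_z$. So
\[
\Phi^*[\omega_{z'}]=c\,[\omega_z]\quad\text{in }H^1(S,\Sigma;\R).
\]
The action of $\Phi$ on cohomology belongs to a countable group. This action determines $c$, because $\omega_z$ and $\omega_{z'}$ have the same non-zero absolute class. So each of our flows is topologically equivalent to only countably many of the others. Keeping one flow from each equivalence class gives (b).
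\end{proof}

\begin{proof}[Proof of Corollary \ref{translation}]
Almost every translation surface of genus $g$ is a suspension of an IET $(\lambda,\pi)$ with $\pi$ principal. Its vertical flow is the special flow under a positive vector $h\in H(\pi)$. The same suspension data over $T_z$ give a translation surface with the same heights. We apply the last part of Theorem \ref{special}, and then the countability argument above. The assertion on IETs is the case $h=(1,\dots,1)$.
\end{proof}

\end{document}
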